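\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dt}{\frac{\mathrm d}{\mathrm d t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\Nrm}[2]{\left\|#1\right\|_{#2}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title[Instability of Every Nonconstant Euler Flow]{Instability of Every Nonconstant Euler Flow in Three-Dimensional Space and on the Three-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

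\begin{document}

\begin{abstract}
Three-dimensional flows of an ideal fluid have long been expected to be unstable, but the known criteria apply only to flows with some special structure. We prove that in $\R^3$, on any flat three-torus, and in any container with a boundary component of genus at least two, the only linearly stable solutions of the incompressible Euler equations are the constant ones. The solution may depend on time, and the perturbations may be measured in energy or in enstrophy. In $\R^3$ the instability is always produced by short waves and has a nonlinear counterpart. Its rate is at least polynomial when the vorticity has compact support.
\end{abstract}

\maketitle

\renewcommand{\contentsname}{Table of Contents}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Omega$ be the whole space $\R^3$, a flat torus $\T^3$ with arbitrary periods, or a smooth bounded connected open subset of $\R^3$. The motion of an ideal fluid in $\Omega$ is governed by the Euler equations
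\begin{equation}\label{eq:Euler}
	\partial_t u+u\cdot\nabla u+\nabla p=0,\qquad \divg u=0,
\end{equation}
with $u\cdot n=0$ on $\partial\Omega$, where $n$ is the outer normal. We fix an integer $s\geq3$. Each admissible initial value $u_0\in H^s(\Omega)$ generates a unique maximal solution
\begin{equation}\label{hyp:reg}\tag{H1}
	u\in C^0([0,T^*),H^s(\Omega))\cap C^1([0,T^*),H^{s-1}(\Omega)),\qquad 0<T^*\leq\infty.
\end{equation}
We write $\omega=\curl u$ for its vorticity and $\omega_0=\curl u_0$. The purpose of this paper is to determine which of these solutions are stable.

\medskip

Infinitesimal perturbations of $u$ solve
\begin{equation}\label{eq:lin}
	\partial_t v+u\cdot\nabla v+v\cdot\nabla u+\nabla q=0,\qquad \divg v=0,
\end{equation}
with $v\cdot n=0$ on $\partial\Omega$. Let $H^k_\sigma$ be the space of divergence free fields in $H^k(\Omega)$ that are tangent to the boundary. On the torus we also require the mean to vanish, so that changes of Galilean frame do not count as perturbations. For integers $0\leq k\leq s-1$, Equation~\eqref{eq:lin} defines bounded operators $S(t):v(0)\mapsto v(t)$ on $H^k_\sigma$ (see for instance~\cite{IM}). We set
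\begin{equation*}
	\lambda_k(t):=\Nrm{S(t)}{H^k_\sigma\to H^k_\sigma},\qquad
	\lambda_k^\ess(t):=\inf_{\mathcal K\text{ compact}}\Nrm{S(t)-\mathcal K}{H^k_\sigma\to H^k_\sigma}\leq\lambda_k(t).
\end{equation*}
The solution $u$ is \emph{linearly stable} in $H^k$ if $\lambda_k$ is bounded on $[0,T^*)$. Otherwise, by the uniform boundedness principle, a residual set of initial perturbations gives unbounded solutions of~\eqref{eq:lin}. The cases $k=0$ and $k=1$ correspond to the energy and the enstrophy. Growth of $\lambda_k^\ess$ is a stronger property: it survives if finitely many linear conditions are imposed on the perturbation, or if finitely many parameters of $u$ are modulated.

\medskip

We can now state the main theorem.

\begin{thm}[Instability of all flows]\label{thm:main}
	Let $\Omega$ be $\R^3$, a flat torus, or a bounded domain with a boundary component of genus at least two. Let $u$ be a nonconstant solution of~\eqref{eq:Euler} satisfying~\eqref{hyp:reg}. Then, for every integer $0\leq k\leq s-1$,
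	\begin{equation*}
		\sup_{0\leq t<T^*}\lambda_k(t)=\infty.
	\end{equation*}
	If $\Omega=\R^3$, the same holds for $\lambda_k^\ess$.
\end{thm}

Constant solutions are linearly stable, so this classifies the linearly stable flows in these domains. The condition on the genus cannot be dropped. Indeed, a rigid rotation of a ball or of a solid torus of revolution has an antisymmetric gradient, so that $\lambda_0\equiv1$.

\medskip

Arnold's method provides many stable planar flows~\cite{AK}. In three dimensions the quadratic form on which it rests is indefinite~\cite{Rouchon,SV}, and instability is expected to be the rule. Yudovich speaks of the inherent instability of ideal flows~\cite{Yudovich}; see also the survey~\cite{FS}. The main tool for proving instability has been the short-wave method of Friedlander and Vishik~\cite{FV} and of Lifschitz and Hameiri~\cite{LH1}, whose spectral theory is developed in~\cite{Vishik,Shvydkoy}. Its use requires information on the particle paths of the flow. Examples are flows with exponential stretching~\cite{FV}, elliptical vortices~\cite{Bayly}, and axisymmetric vortex rings~\cite{LH2}. Recently Dai~\cite{Dai} obtained exponential growth for a family of the compactly supported steady flows of Gavrilov~\cite{Gavrilov}. On the torus, Dullin and Worthington~\cite{DW} studied a family of shear flows and found that some of them are spectrally stable and yet linearly unstable.

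For time-dependent flows, Vasseur and Vishik~\cite{VV} showed that every solution with $T^*<\infty$ is linearly unstable, and Lafleche, Vasseur and Vishik~\cite{LVV} proved the same within the axisymmetric class. Theorem~\ref{thm:main} assumes no blow-up, no steadiness and no symmetry, and in $\R^3$ it assumes no decay beyond~\eqref{hyp:reg}.

\medskip

For localized flows we obtain lower bounds that hold at every time. They extend to a large class of flows in star-shaped containers.

\begin{thm}[Rates of growth]\label{thm:rate}
	Let $u$ be a nonzero solution of~\eqref{eq:Euler} satisfying~\eqref{hyp:reg}. In each of the following cases there is $c>0$ such that $\lambda_0^\ess(t)\geq c\,t^\gamma$ for all $t\in[0,T^*)$.
	\begin{enumerate}
		\item[(i)] $\gamma=3/8$, if $\Omega=\R^3$ and either $\omega_0$ has compact support or $(1+|x|)\,u_0\in L^1$.
		\item[(ii)] $\gamma=1$, if $\Omega=\R^3$ and either $u$ vanishes outside a fixed ball, or $u$ is a travelling wave with nonzero speed and compactly supported vorticity.
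		\item[(iii)] $\gamma=1$, if $\Omega$ is bounded, and $x\cdot n>0$ and $\omega_0\cdot n=0$ on $\partial\Omega$.
	\end{enumerate}
\end{thm}

Case~(ii) contains every compactly supported steady flow and every travelling vortex ring with compact core, provided they are of class $H^3$. Case~(iii) contains every flow in a convex container whose initial value satisfies the no-slip condition.

\medskip

The short waves behind Theorem~\ref{thm:main} can also be followed under the nonlinear evolution.

\begin{cor}\label{cor}
	Let $u$ be a nonzero solution of~\eqref{eq:Euler} in $\R^3$ satisfying~\eqref{hyp:reg}. Let $0\leq k\leq s$ be an integer and let $\delta,K>0$. Then there are $t<T^*$ and a divergence free field $w_0\in C_c^\infty(\R^3)$ with $\Nrm{w_0}{H^s}=\delta$, such that the $H^s$ solution $\tilde u$ with initial value $u_0+w_0$ exists on $[0,t]$ and
	\begin{equation*}
		\Nrm{\tilde u(t)-u(t)}{H^k}\geq K\Nrm{w_0}{H^k}.
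	\end{equation*}
	In particular, $u$ is Lyapunov unstable in $H^s$.
\end{cor}

\medskip

To prove these results we compare $\lambda_k$ with the deformation of the fluid. Let $X_t$ be the flow of $u$, so that $\partial_tX_t(a)=u(t,X_t(a))$ and $X_0(a)=a$. With $|\cdot|$ the operator norm of matrices, define
\begin{equation*}
	F(t,a):=DX_t(a),\qquad \Lambda(t):=\sup_{a\in\Omega}|F(t,a)^{-1}|.
\end{equation*}
The main step in the whole space is the following rigidity statement.

\begin{prop}[Unbounded deformation]\label{prop:space}
	Let $u$ be a solution of~\eqref{eq:Euler} in $\R^3$ satisfying~\eqref{hyp:reg}. If $\Lambda$ is bounded on $[0,T^*)$, then $u=0$.
\end{prop}

The closest earlier results are those of Shankar~\cite{Shankar} and of Alazard and Said~\cite{AS}. Shankar derived a conservation law from the scaling symmetry of the action. He deduced that $\int|X_t-a\cdot\nabla X_t|^2\dd a$ grows for decaying solutions, which excludes periodic motions of the particles. This weighted integral over all of space is not controlled by $\Lambda$. Alazard and Said proved that the deformation is unbounded for flows on $\T^2$ and, by Shankar's identity, for finite energy flows on $\R^2$ with compactly supported vorticity. Our proof of Proposition~\ref{prop:space} localizes Shankar's identity at the scale $t^{2/5}$, which is exactly critical for finite energy data. On $\T^2$ the argument of~\cite{AS} uses the rotation angle of $F$, which is specific to two dimensions. On compact domains we use instead a topological argument, in the spirit of Newman's theorem on periodic transformations~\cite{Newman}.

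\begin{remark}\label{rmk:limits}
	We do not claim that the growth is exponential. Moreover, on the compact domains of Theorem~\ref{thm:main}, the proof gives an alternative: either $\lambda_k^\ess$ is unbounded, or the particular solution $u+t\,\partial_tu$ of~\eqref{eq:lin} is unbounded (on the torus, in the frame where $u$ has zero mean). Steady flows, with zero mean in the periodic case, fall in the first case. We do not know whether all flows do.
\end{remark}

\section{Set up of the proof}\label{sec:setup}

We omit $\Omega$ from the notation of function spaces and write $(Du)_{ij}=\partial_ju_i$. The quantity $E:=\Nrm{u(t)}{L^2}^2$ is constant in time. Since $\det F=1$, we have $\Lambda\geq1$ and $|F|\leq\Lambda^2$. We recall Cauchy's formula
\begin{equation}\label{eq:Cauchy}
	\omega(t,X_t(a))=F(t,a)\,\omega_0(a).
\end{equation}
By the Beale--Kato--Majda criterion (see~\cite{BKM}, and~\cite{Ferrari,SY} for bounded domains), a solution with bounded vorticity is global. Therefore
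\begin{equation}\label{eq:global}
	\sup_{t<T^*}\Lambda(t)\leq L\quad\Longrightarrow\quad \sup_{t<T^*}\Nrm{\omega(t)}{L^\infty}\leq L^2\Nrm{\omega_0}{L^\infty}\ \text{ and }\ T^*=\infty.
\end{equation}

Two further statements on the deformation complete Proposition~\ref{prop:space}. All three are proved in Section~\ref{sec:deformation}.

\begin{prop}\label{prop:rate}
	In each case of Theorem~\ref{thm:rate}, there is $c>0$ such that $\Lambda(t)\geq c\,t^\gamma$ on $[0,T^*)$.
\end{prop}

\begin{prop}\label{prop:compact}
	Let $u$ be a solution of~\eqref{eq:Euler} satisfying~\eqref{hyp:reg}. Assume either that $\Omega$ is a flat torus and $u$ has zero mean, or that $\Omega$ is bounded and has a boundary component of genus at least two. If $\Lambda$ is bounded and $\Nrm{\partial_tu(t)}{L^2}\to0$ as $t\to\infty$, then $u=0$.
\end{prop}

A short wave carried by the particle $X_t(a)$ has a wave vector $\xi_t$ and an amplitude $b_t$. With $A_t:=Du(t,X_t(a))$, they solve the system of~\cite{FV,LH1}:
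\begin{equation}\label{eq:ODE}
	\dot\xi_t=-A_t^T\xi_t,\qquad \dot b_t=-A_tb_t+2\,\frac{\xi_t\cdot A_tb_t}{|\xi_t|^2}\,\xi_t.
\end{equation}
Since $\partial_tF=A_tF$, we have $\xi_t=F(t,a)^{-T}\xi_0$. The product $b_t\cdot\xi_t$ is constant. We define
\begin{equation*}
	\beta_k(t):=\sup\left\{|\xi_t|^k\,|b_t|\ :\ a\in\Omega,\ |\xi_0|=|b_0|=1,\ b_0\cdot\xi_0=0\right\}.
\end{equation*}
The next two propositions, proved in Section~\ref{sec:instability}, place this quantity between the deformation and the essential norm.

\begin{prop}\label{prop:beta}
	For $t<T^*$ we have $\beta_0(t)\geq\Lambda(t)$, and $\beta_k(t)\geq\Lambda(t)^{k-1/2}$ for every $k\geq1$.
\end{prop}

\begin{prop}\label{prop:lambda}
	For $t<T^*$ and every integer $0\leq k\leq s-1$ we have $\lambda_k^\ess(t)\geq\beta_k(t)$.
\end{prop}

Both theorems follow from these five propositions.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rate}]
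	Propositions~\ref{prop:beta} and~\ref{prop:lambda} give
	\begin{equation}\label{eq:chain}
		\lambda_0^\ess\geq\Lambda,\qquad \lambda_k\geq\lambda_k^\ess\geq\Lambda^{1/2}\quad(0\leq k\leq s-1).
	\end{equation}
	Hence Theorem~\ref{thm:rate} follows from Proposition~\ref{prop:rate}, and the case $\Omega=\R^3$ of Theorem~\ref{thm:main} follows from Proposition~\ref{prop:space}.

	Let now $\Omega$ be one of the other domains of Theorem~\ref{thm:main}, and suppose that $\lambda_k$ is bounded. On the torus we may assume that $u$ has zero mean, since a Galilean transformation only composes $S(t)$ with a translation. By~\eqref{eq:chain} and~\eqref{eq:global}, $\Lambda$ is bounded and $T^*=\infty$. The field $v=u+t\,\partial_tu$ belongs to $C^0([0,\infty),H^2_\sigma)$, and it solves~\eqref{eq:lin} with $q=2p+t\,\partial_tp$. Thus $v(t)=S(t)u_0$, and
	\begin{equation*}
		t\Nrm{\partial_tu(t)}{L^2}\leq\lambda_k(t)\Nrm{u_0}{H^k}+\sqrt E
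	\end{equation*}
	is bounded. Proposition~\ref{prop:compact} gives $u=0$, so the original solution was constant.
\end{proof}

\section{Growth of the deformation}\label{sec:deformation}

\subsection{A localized virial estimate}

In this subsection and the next, $\Omega$ is $\R^3$ or a bounded domain. We denote by $\PP$ the Leray projector and by $B_r$ the ball of radius $r$ centered at the origin. Let $\phi_0\in C^1(\overline\Omega)$ with $\nabla\phi_0\in L^2$, and let $\phi$ be the $C^1$ solution of
\begin{equation}\label{eq:phi}
	\partial_t\phi+u\cdot\nabla\phi=\tfrac12|u|^2-p,\qquad\phi(0)=\phi_0.
\end{equation}
We use the classical impulse variable (see~\cite{Oseledets})
\begin{equation*}
	m:=u-\nabla\phi,\qquad m_0:=u_0-\nabla\phi_0.
\end{equation*}
By~\eqref{eq:Euler} and~\eqref{eq:phi},
\begin{equation*}
	\partial_t\big(F^T\,u\circ X_t\big)=F^T\big((Du)^Tu-\nabla p\big)\circ X_t=\nabla\big((\tfrac12|u|^2-p)\circ X_t\big)=\partial_t\nabla(\phi\circ X_t).
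\end{equation*}
This gives Weber's formula
\begin{equation}\label{eq:Weber}
	m(t,X_t(a))=F(t,a)^{-T}m_0(a),\qquad\text{hence}\qquad |m(t,X_t(a))|\leq\Lambda(t)\,|m_0(a)|.
\end{equation}
In particular $m(t)$ and $\nabla\phi(t)$ belong to $L^2$. Since $u$ is orthogonal to gradients,
\begin{equation}\label{eq:orth}
	u=\PP m,\qquad \int u\cdot\nabla\phi=0,\qquad \Nrm{m}{L^2}^2=\Nrm{u}{L^2}^2+\Nrm{\nabla\phi}{L^2}^2.
\end{equation}

Fix a radial function $\chi\in C_c^\infty(B_2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$. For $R>0$, set $Z_R(x):=\chi(x/R)\,x$.

\begin{lem}\label{lem:virial}
	Let $\Omega=\R^3$. There is a constant $C$, depending only on $\chi$, such that for all $R>0$ and $t<T^*$,
	\begin{equation*}
		\left|\dt\int Z_R\cdot m\dd x-\frac52\,E\right|\leq C\Nrm{m}{L^2}\Nrm{u}{L^2(\R^3\setminus B_R)}.
	\end{equation*}
\end{lem}

\begin{proof}
	The radial field $Z=Z_R$ is a gradient and lies in $L^2$, so $\int Z\cdot u=0$ at all times. This has two consequences:
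	\begin{equation*}
		\int Z\cdot m=\int\phi\divg Z,\qquad 0=\dt\int Z\cdot u=\int\big(u\cdot(DZ)u+p\divg Z\big).
	\end{equation*}
	We differentiate the first identity using~\eqref{eq:phi}, eliminate the pressure with the second, and add $3\int u\cdot\nabla\phi=0$. We obtain
	\begin{equation*}
		\dt\int Z\cdot m=\int\Big(u\cdot(DZ)u+\tfrac12|u|^2\divg Z+(3-\divg Z)\,u\cdot\nabla\phi\Big).
	\end{equation*}
	In $B_R$ the integrand equals $\frac52|u|^2$. Outside $B_R$ it differs from $\frac52|u|^2$ by at most $C|u|(|u|+|\nabla\phi|)$, because $DZ$ is bounded independently of $R$. The Cauchy--Schwarz inequality and~\eqref{eq:orth} finish the proof.
\end{proof}

The second ingredient is that a particle cannot travel far without either deforming the fluid or dragging a large volume along. Let $d(t):=\sup_a|X_t(a)-a|$.

\begin{lem}\label{lem:displacement}
	Let $\Omega=\R^3$. Then $d(t)^5\leq 64\,E\,t^2\,\Lambda(t)^3$ for all $t<T^*$.
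\end{lem}

\begin{proof}
	The map $Y(x):=X_t^{-1}(x)-x$ is $2\Lambda(t)$-Lipschitz, and $\sup|Y|=d(t)$. Since the flow preserves volume,
	\begin{equation*}
		\Nrm{Y}{L^2}=\Nrm{X_t-\mathrm{id}}{L^2}\leq\int_0^t\Nrm{u(\tau)}{L^2}\dd\tau=t\sqrt E.
	\end{equation*}
	If $|Y(x)|=\ell$, then $|Y|\geq\ell/2$ on the ball of center $x$ and radius $\ell/(4\Lambda(t))$. Therefore $\frac{\pi}{192}\,\ell^5\,\Lambda(t)^{-3}\leq E\,t^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:space}]
	Assume that $\Lambda\leq L$ and $E>0$. The solution is global by~\eqref{eq:global}, and $d(t)\leq\kappa\,t^{2/5}$ with $\kappa:=(64EL^3)^{1/5}$. We take $\phi_0=0$, so that $m_0=u_0$ and $\Nrm{m(t)}{L^2}\leq L\sqrt E$.

	Fix $r>0$ and write $m=m'+m''$, where $m'(t)$ is equal to $m(t)$ on $X_t(B_r)$ and to zero elsewhere. By~\eqref{eq:Weber}, for all $t\geq0$,
	\begin{equation*}
		\Nrm{m'(t)}{L^1}\leq M_r:=L\Nrm{u_0}{L^1(B_r)},\qquad \Nrm{m''(t)}{L^2}\leq\delta_r:=L\Nrm{u_0}{L^2(\R^3\setminus B_r)}.
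	\end{equation*}
	Given $T>0$, we choose
	\begin{equation*}
		R:=2\,(r+\kappa\,T^{2/5}).
	\end{equation*}
	Then $m'(t)$ vanishes outside $B_{R/2}$ for $t\leq T$. Away from the diagonal, the kernel of $\PP$ is bounded by $C|x-y|^{-3}$. Hence $|\PP m'(t,x)|\leq CM_r|x|^{-3}$ for $|x|\geq R$. Since $u=\PP m'+\PP m''$, we deduce
	\begin{equation*}
		\Nrm{u(t)}{L^2(\R^3\setminus B_R)}\leq CM_rR^{-3/2}+\delta_r\qquad(0\leq t\leq T).
	\end{equation*}
	Moreover $\int Z_R\cdot m_0=0$, and since $\Nrm{Z_R}{L^2}\leq CR^{5/2}$,
	\begin{equation*}
		\left|\int Z_R\cdot m(T)\right|\leq R\,M_r+CR^{5/2}\delta_r.
	\end{equation*}
	We integrate Lemma~\ref{lem:virial} over $[0,T]$ and divide by $T$:
	\begin{equation*}
		\frac52\,E\leq\frac{R\,M_r}{T}+C\,\frac{R^{5/2}}{T}\,\delta_r+CL\sqrt E\,\big(M_rR^{-3/2}+\delta_r\big).
	\end{equation*}
	Here $C$ depends only on $\chi$. Let $T\to\infty$ with $r$ fixed. Since $R^{5/2}/T\to(2\kappa)^{5/2}$, we get
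	\begin{equation*}
		E\leq C\big(\kappa^{5/2}+L\sqrt E\big)\,\delta_r.
	\end{equation*}
	The right-hand side tends to zero as $r\to\infty$, which is a contradiction.
\end{proof}

\subsection{Rates of deformation}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
	Since $\Lambda\geq1$, it is enough to consider large $t$. Constants may now depend on $u$.

	\emph{Case (i).} We first choose $\phi_0$ so that $(1+|x|)\,m_0\in L^1$. If $(1+|x|)\,u_0\in L^1$, we take $\phi_0=0$. If $\supp\omega_0\subset B_r$, then $u_0=\nabla\psi$ on the simply connected set $\{|x|>r\}$. In that case we take $\phi_0=(1-\chi(x/2r))\,\psi$, and $m_0$ has compact support.

	By~\eqref{eq:Weber},
	\begin{equation*}
		\int|x|\,|m(t,x)|\dd x\leq\Lambda(t)\int\big(|a|+d(t)\big)\,|m_0(a)|\dd a\leq C\Lambda(t)\,(1+d(t)).
	\end{equation*}
	We integrate Lemma~\ref{lem:virial} over $[0,t]$ and let $R\to\infty$. Dominated convergence gives Shankar's identity in the form
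	\begin{equation*}
		\int x\cdot m(t)=\int x\cdot m_0+\frac52\,E\,t.
	\end{equation*}
	Consequently
	\begin{equation}\label{eq:rate}
		t\leq C\Lambda(t)\,(1+d(t)).
	\end{equation}
	For $t\geq1$, Lemma~\ref{lem:displacement} turns this into $t\leq C\,t^{2/5}\Lambda(t)^{8/5}$, that is, $\Lambda(t)\geq c\,t^{3/8}$.

	\emph{Case (ii).} If $u$ vanishes outside a fixed ball, then $d$ is bounded and~\eqref{eq:rate} gives the claim. Let next $u(t,x)=u_0(x-te)$ with $e\neq0$. Since $u_0\in L^2$ is nonzero and divergence free, there is a point $a$ with $\omega_0(a)\neq0$. By~\eqref{eq:Cauchy}, $X_t(a)\in te+\supp\omega_0$. Hence $d(t)\geq|e|\,t-C$, and Lemma~\ref{lem:displacement} gives $\Lambda(t)^3\geq c\,t^3$ for large $t$.

	\emph{Case (iii).} Since $x\cdot n>0$, the boundary is diffeomorphic to a sphere. The condition $\omega_0\cdot n=0$ says that the restriction of the form $u_0\cdot\mathrm dx$ to $\partial\Omega$ is closed, hence exact. We can thus choose $\phi_0$ so that $m_0$ is normal to $\partial\Omega$. The matrix $F$ maps tangent planes of $\partial\Omega$ to tangent planes, so by~\eqref{eq:Weber} $m(t)$ remains normal to $\partial\Omega$. Therefore $u\cdot\nabla\phi=|u|^2$ on $\partial\Omega$, and~\eqref{eq:phi} becomes
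	\begin{equation*}
		\partial_t\phi=-\tfrac12|u|^2-p\qquad\text{on }\partial\Omega.
	\end{equation*}
	Since $\int_\Omega x\cdot u=0$ at all times, we have
	\begin{equation*}
		\int_\Omega x\cdot m=3\int_\Omega\phi-\int_{\partial\Omega}\phi\;x\cdot n,\qquad
		0=\dt\int_\Omega x\cdot u=E+3\int_\Omega p-\int_{\partial\Omega}p\;x\cdot n.
	\end{equation*}
	It follows that
	\begin{align*}
		\dt\int_\Omega x\cdot m&=3\int_\Omega\big(\tfrac12|u|^2-p\big)+\int_{\partial\Omega}\big(\tfrac12|u|^2+p\big)\,x\cdot n\\
		&=\frac52\,E+\frac12\int_{\partial\Omega}|u|^2\,x\cdot n\ \geq\ \frac52\,E.
	\end{align*}
	By~\eqref{eq:Weber}, we conclude that $\frac52Et\leq2\,\Lambda(t)\Nrm{m_0}{L^1}\sup_\Omega|x|$.
\end{proof}

\begin{remark}
	The linear rate for $\Lambda$ in case~(ii) cannot be improved. For Gavrilov's flows, the particle motion is linear in Baldi's action-angle coordinates (recalled in~\cite[Section~1.2]{Dai}), so that $\Lambda(t)\leq C(1+t)$.
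\end{remark}

\subsection{Compact domains}

The following lemma is a topological obstruction to bounded deformation for autonomous flows. It does not involve the Euler equations.

\begin{lem}\label{lem:Newman}
	Let $M$ be a compact connected oriented Riemannian manifold of dimension $N$, possibly with boundary. Let $U$ be a continuous vector field generating a flow $\Phi_\tau$ that preserves $\partial M$, and assume that the maps $\Phi_\tau$, $\tau\geq0$, are uniformly Lipschitz. Let $\alpha_1,\dots,\alpha_N$ be smooth closed one-forms with $\alpha_j(U)=0$ on $\partial M$. Assume that for each $j$ and each $\tau\geq0$, the function
	\begin{equation*}
		f_j(\tau,x):=\int_0^\tau\alpha_j(U)(\Phi_\sigma(x))\dd\sigma
	\end{equation*}
	vanishes at some point $x\in M$. Then
	\begin{equation*}
		\int_{\{U\neq0\}}\alpha_1\wedge\dots\wedge\alpha_N=0.
	\end{equation*}
\end{lem}

\begin{proof}
	Let $\ell$ be a Lipschitz path from $x$ to $y$. Since $\alpha_j$ is closed,
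	\begin{equation*}
		f_j(\tau,y)-f_j(\tau,x)=\int_{\Phi_\tau\circ\ell}\alpha_j-\int_\ell\alpha_j.
	\end{equation*}
	The functions $f_j(\tau,\cdot)$ are therefore uniformly Lipschitz. Each of them has a zero, so they are also uniformly bounded. By the Arzel\`a--Ascoli theorem, the averages $T^{-1}\int_0^Tf_j(\tau,\cdot)\dd\tau$ converge uniformly, along a sequence $T\to\infty$, to Lipschitz functions $h_j$. These vanish on $\partial M$ and on $\{U=0\}$.

	We average in $\tau$ the identity $f_j(\tau+\sigma,x)=f_j(\sigma,x)+f_j(\tau,\Phi_\sigma(x))$. As $f_j$ is bounded, this gives
	\begin{equation*}
		h_j(x)=f_j(\sigma,x)+h_j(\Phi_\sigma(x)).
	\end{equation*}
	Differentiating at $\sigma=0$, we find that $\tilde\alpha_j:=\alpha_j+\mathrm dh_j$ satisfies $\tilde\alpha_j(U)=0$ wherever $h_j$ is differentiable. Hence $\tilde\alpha_1\wedge\dots\wedge\tilde\alpha_N=0$ almost everywhere on $\{U\neq0\}$. On $\{U=0\}$ we have $\mathrm dh_j=0$, and so $\tilde\alpha_j=\alpha_j$, almost everywhere. Finally,
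	\begin{equation*}
		\int_M\tilde\alpha_1\wedge\dots\wedge\tilde\alpha_N=\int_M\alpha_1\wedge\dots\wedge\alpha_N.
	\end{equation*}
	This is Stokes' formula when the $h_j$ are smooth and supported in the interior, and it extends to $h_j\in W^{1,N}_0(M)$ by density. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
	Let $\Lambda\leq L$. By~\eqref{eq:global} and elliptic regularity, $u(t)$ is bounded in $W^{1,4}\subset C^{1/4}$. We choose $t_i\to\infty$ such that $u(t_i)$ converges uniformly to a field $U$. This field is divergence free and tangent to the boundary, and $\Nrm{U}{L^2}^2=E$. Its curl is bounded, so it is log-Lipschitz and generates a unique flow $\Phi_\tau$.

	Since $\Nrm{\partial_tu}{L^2}\to0$, we have $u(t_i+\tau)\to U$ in $L^2$, locally uniformly in $\tau\geq0$. The H\"older bound makes this convergence uniform in $x$. By uniqueness of the trajectories of $U$, the maps $X_{t_i+\tau}\circ X_{t_i}^{-1}$ converge uniformly to $\Phi_\tau$. They preserve volume and each boundary component, and their differentials are bounded by $L^3$. Hence the maps $\Phi_\tau$, $\tau\geq0$, preserve volume and each boundary component, and are uniformly Lipschitz. It remains to show that the open set $G:=\{x\in\Omega:U(x)\neq0\}$ is empty, since this implies $E=0$.

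	\emph{The torus.} We apply Lemma~\ref{lem:Newman} with $\alpha_j=\mathrm dx_j$. The field $U$ has zero mean and $\Phi_\sigma$ preserves volume, so $f_j(\tau,\cdot)$ has zero mean and vanishes somewhere. The lemma says that $G$ has zero volume. Thus $G$ is empty.

	\emph{Bounded domains.} Let $\Sigma$ be a boundary component of genus at least two. By the Poincar\'e--Hopf theorem $U$ has a zero on $\Sigma$, and the functions $f_j$ vanish at that point for any choice of the forms. We first apply Lemma~\ref{lem:Newman} on $M=\Sigma$, to a nonzero harmonic one-form $\alpha$ and its Hodge dual $*\alpha$. It gives $\int_{\Sigma\cap\{U\neq0\}}|\alpha|^2=0$. As $\alpha$ has finitely many zeros, $U=0$ on $\Sigma$.

	Let now $O:=\R^3\setminus(\partial\Omega\setminus\Sigma)$ and $\zeta\in C_c^\infty(O)$. Choose $\eta\in C_c^\infty(O)$ equal to $1$ near $\supp\zeta$. We apply the lemma on $M=\overline\Omega$ to the forms $\mathrm d\zeta$, $\mathrm d(\eta x_2)$, $\mathrm d(\eta x_3)$. This is allowed because $U=0$ on $\Sigma$ and the forms vanish on the rest of the boundary. We obtain $\int_G\partial_1\zeta=0$, and likewise $\int_G\partial_2\zeta=\int_G\partial_3\zeta=0$. Hence the indicator function of $G$ is almost everywhere constant on each component of $O$. The component containing $\Omega$ contains a neighborhood of $\Sigma$, and therefore a nonempty open set disjoint from $\Omega$. The constant is thus zero, and $G$ is empty.
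\end{proof}

\section{Proof of the linear instability}\label{sec:instability}

\subsection{Control of the deformation by \texorpdfstring{$\beta$}{beta}}

We use two conservation laws of the system~\eqref{eq:ODE}. The first holds for wave vectors orthogonal to the vorticity, a choice made in~\cite{LVV} to control the swirl of the amplitude. The second is the conserved triple product of~\cite{VV}.

\begin{proof}[Proof of Proposition~\ref{prop:beta}]
	Fix $a\in\Omega$ and let $\nu:=|F(t,a)^{-1}|$. Set $\omega_\tau:=\omega(\tau,X_\tau(a))$, so that $(A_\tau-A_\tau^T)y=\omega_\tau\times y$ for all $y\in\R^3$.

	Choose a unit vector $b_0$ with $|F(t,a)b_0|=1/\nu$, and a unit vector $\xi_0$ orthogonal to both $b_0$ and $\omega_0(a)$. Let $y_\tau:=F(\tau,a)b_0$. By~\eqref{eq:Cauchy} and the formula $\xi_\tau=F^{-T}\xi_0$, the vectors $y_\tau$ and $\omega_\tau$ lie in the plane $\xi_\tau^\perp$, and so does $b_\tau$. Hence
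	\begin{equation*}
		\frac{\mathrm d}{\mathrm d\tau}(b_\tau\cdot y_\tau)=-A_\tau b_\tau\cdot y_\tau+b_\tau\cdot A_\tau y_\tau=b_\tau\cdot(\omega_\tau\times y_\tau)=0.
	\end{equation*}
	Thus $1=b_t\cdot y_t\leq|b_t|/\nu$, which proves $\beta_0(t)\geq\nu$.

	For $k\geq1$, choose instead a unit vector $\xi_0$ with $|\xi_t|=\nu$. Complete it to a direct orthonormal basis $(b_0',b_0'',\xi_0)$, and let $b',b''$ be the corresponding amplitudes. Since $A$ has zero trace,
	\begin{align*}
		\frac{\mathrm d}{\mathrm d\tau}\det(b',b'',\xi)&=-\det(Ab',b'',\xi)-\det(b',Ab'',\xi)-\det(b',b'',A^T\xi)\\
		&=\det(b',b'',\omega\times\xi)=0,
	\end{align*}
	because the last three vectors are orthogonal to $\xi$. Therefore $1\leq|b_t'|\,|b_t''|\,\nu$. One of the two amplitudes has length at least $\nu^{-1/2}$, and so $\beta_k(t)\geq\nu^{k-1/2}$. We conclude by taking the supremum over $a$.
\end{proof}

\subsection{Control of \texorpdfstring{$\beta$}{beta} by the linearized evolution}

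Bounds such as Proposition~\ref{prop:lambda} are classical for smooth steady flows~\cite{Vishik,Shvydkoy}, and a time-dependent version is in~\cite{VV}. We give a complete proof by concentrating the perturbation at a point, which only uses the continuity of $Du$. We will need the energy estimate: if $w$ solves~\eqref{eq:lin} with a source term $f$, then
\begin{equation}\label{eq:energy}
	\Nrm{w(t)}{L^2}\leq e^{\int_0^t\Nrm{Du}{L^\infty}\dd\tau}\left(\Nrm{w(0)}{L^2}+\int_0^t\Nrm{f}{L^2}\dd\tau\right).
\end{equation}
We normalize the Sobolev norms by $\Nrm{v}{H^k}^2=\sum_{j\leq k}\Nrm{\nabla^jv}{L^2}^2$.

\begin{lem}\label{lem:packet}
	Let $t<T^*$, let $k\geq0$ be an integer and let $0<K<\beta_k(t)$. There are divergence free fields $v^\eps(\tau)\in C_c^\infty(\Omega)$, of class $C^1$ in $\tau\in[0,t]$ and with zero mean, that have the following properties as $\eps\to0$.
	\begin{enumerate}
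		\item[(a)] $v^\eps$ solves~\eqref{eq:lin} with a source term that tends to zero in $L^1((0,t),L^2)$.
		\item[(b)] $\Nrm{v^\eps(0)}{L^1}\to0$, and $\eps^j\Nrm{v^\eps(0)}{H^j}\to c_j\in(0,\infty)$ for each integer $j\geq0$.
		\item[(c)] If $z^\eps\in H^k$ and $\Nrm{z^\eps-v^\eps(t)}{L^2}\to0$, then $\liminf\eps^k\Nrm{z^\eps}{H^k}>K\,c_k$.
	\end{enumerate}
\end{lem}

\begin{proof}
	Choose $(a,\xi_0,b_0)$ in the definition of $\beta_k(t)$ such that $|\xi_t|^k|b_t|>K$. For $\eta$ near $\xi_0$, let $(\xi_\tau(\eta),b_\tau(\eta))$ be the solution of~\eqref{eq:ODE} along the same trajectory, whose initial values are $\eta$ and the orthogonal projection of $b_0$ on $\eta^\perp$. By continuity, on a small ball centered at $\xi_0$, of radius less than $1/2$,
	\begin{equation}\label{eq:ball}
		|\xi_t(\eta)|^k\,|b_t(\eta)|>K\,|\eta|^k\,|b_0(\eta)|>0.
	\end{equation}
	Let $g\neq0$ be a smooth real function with compact support in this ball, and set
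	\begin{align*}
		V(\tau,y)&:=\int g(\eta)\,b_\tau(\eta)\cos\big(\xi_\tau(\eta)\cdot y\big)\dd\eta,\\
		Q(\tau,y)&:=-2\int g(\eta)\,\frac{\xi_\tau(\eta)\cdot A_\tau b_\tau(\eta)}{|\xi_\tau(\eta)|^2}\,\sin\big(\xi_\tau(\eta)\cdot y\big)\dd\eta.
	\end{align*}
	By~\eqref{eq:ODE},
	\begin{equation}\label{eq:affine}
		\partial_\tau V+(A_\tau y)\cdot\nabla V+A_\tau V+\nabla Q=0,\qquad\divg V=0.
	\end{equation}
	The map $\eta\mapsto\xi_\tau(\eta)$ is linear with determinant one. Hence $V$ and $Q$ are Schwartz functions of $y$, whose Fourier transforms have compact support away from the origin. By Plancherel's formula, with an absolute constant $C_0$,
	\begin{equation*}
		\Nrm{\nabla^jV(\tau)}{L^2(\R^3)}^2=C_0\int g(\eta)^2\,|\xi_\tau(\eta)|^{2j}\,|b_\tau(\eta)|^2\dd\eta.
	\end{equation*}
	Let $c_j:=\Nrm{\nabla^jV(0)}{L^2(\R^3)}>0$. Inequality~\eqref{eq:ball} gives
	\begin{equation}\label{eq:gain}
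		\Nrm{\nabla^kV(t)}{L^2(\R^3)}>K\,c_k.
	\end{equation}

	We now localize. Choose $r>0$ such that the closed ball of center $X_\tau(a)$ and radius $2r$ is embedded in $\Omega$ for all $\tau\leq t$. The field $\Psi:=\curl(-\Delta)^{-1}V$ is Schwartz and $\curl\Psi=V$. Set
	\begin{equation*}
		V^\eps:=\curl\big(\chi(\eps y/r)\,\Psi\big),\qquad Q^\eps:=\chi(\eps y/r)\,Q.
	\end{equation*}
	Then $(V^\eps,\partial_\tau V^\eps,Q^\eps)\to(V,\partial_\tau V,Q)$ in the Schwartz space, uniformly in $\tau\in[0,t]$. With $y=(x-X_\tau(a))/\eps$, we define
	\begin{equation*}
		v^\eps(\tau,x):=\eps^{-3/2}\,V^\eps(\tau,y),\qquad q^\eps(\tau,x):=\eps^{-1/2}\,Q^\eps(\tau,y).
	\end{equation*}
	The field $v^\eps$ is the curl of a compactly supported field, and~(b) follows by scaling.

	The pair $(v^\eps,q^\eps)$ solves~\eqref{eq:lin} with the source term $\eps^{-3/2}R^\eps(\tau,y)$, where
	\begin{align*}
		R^\eps&:=\partial_\tau V^\eps+U^\eps\cdot\nabla V^\eps+(DU^\eps)V^\eps+\nabla Q^\eps,\\
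		U^\eps(\tau,y)&:=\eps^{-1}\big(u(\tau,X_\tau(a)+\eps y)-u(\tau,X_\tau(a))\big).
	\end{align*}
	For $|y|\leq2r/\eps$ we have $|U^\eps|\leq C|y|$ and $|DU^\eps|\leq C$. Moreover $U^\eps\to A_\tau y$ and $DU^\eps\to A_\tau$ pointwise. By~\eqref{eq:affine} and dominated convergence, $R^\eps\to0$ in $L^1((0,t),L^2(\R^3))$. This proves~(a).

	Finally, if $z^\eps$ is as in~(c), then $\eps^{3/2}z^\eps(X_t(a)+\eps y)\to V(t,y)$ in $L^2(B_\rho)$ for every $\rho>0$. By weak lower semicontinuity,
	\begin{equation*}
		\liminf_{\eps\to0}\,\eps^k\Nrm{\nabla^kz^\eps}{L^2}\geq\Nrm{\nabla^kV(t)}{L^2(B_\rho)}.
	\end{equation*}
	We let $\rho\to\infty$ and use~\eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lambda}]
	Let $0<K<\beta_k(t)$ and let $v^\eps$ be given by Lemma~\ref{lem:packet}. By~(a) and~\eqref{eq:energy}, $S(t)v^\eps(0)-v^\eps(t)\to0$ in $L^2$. By~(b), $\eps^kv^\eps(0)$ converges weakly to zero in $H^k_\sigma$, and its norm tends to $c_k$. For any compact operator $\mathcal K$ we thus have $\eps^k\mathcal Kv^\eps(0)\to0$ in $H^k$, and~(c) gives
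	\begin{equation*}
		c_k\Nrm{S(t)-\mathcal K}{H^k_\sigma\to H^k_\sigma}\geq\liminf_{\eps\to0}\,\eps^k\Nrm{S(t)v^\eps(0)}{H^k}>K\,c_k.
	\end{equation*}
	Hence $\lambda_k^\ess(t)\geq K$, and we let $K$ tend to $\beta_k(t)$.
\end{proof}

\section{Proof of Corollary~\ref{cor}}

The idea of turning a large deformation into nonlinear instability, by means of a concentrated perturbation, is due to Koch~\cite{Koch} in two dimensions. Here it reduces to Lemma~\ref{lem:packet}.

By Propositions~\ref{prop:space} and~\ref{prop:beta}, there is $t<T^*$ with $\beta_k(t)>K$. Let $v^\eps$ be given by Lemma~\ref{lem:packet}, and set
\begin{equation*}
	\mu_\eps:=\frac{\delta}{\Nrm{v^\eps(0)}{H^s}},\qquad w_0^\eps:=\mu_\eps\,v^\eps(0).
\end{equation*}
Then $\Nrm{w_0^\eps}{H^s}=\delta$, and $\Nrm{w_0^\eps}{L^2}=O(\eps^s)$ by~(b). By interpolation, $w_0^\eps\to0$ in $H^{s'}$ for any fixed $s'\in(5/2,s)$.

The Euler equations are locally well posed in $H^{s'}(\R^3)$, with continuous dependence on the initial value on compact subintervals of the lifespan, and with persistence of higher regularity~\cite{KP}. Hence, for small $\eps$, the $H^s$ solution $\tilde u^\eps$ with initial value $u_0+w_0^\eps$ exists on $[0,t]$, and
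\begin{equation*}
	\theta_\eps:=\sup_{\tau\leq t}\Nrm{D(\tilde u^\eps-u)(\tau)}{L^\infty}\underset{\eps\to0}{\longrightarrow}0.
\end{equation*}
The field $w^\eps:=(\tilde u^\eps-u)/\mu_\eps$ has initial value $v^\eps(0)$. It solves~\eqref{eq:lin} with the source term $-w^\eps\cdot\nabla(\tilde u^\eps-u)$, whose $L^2$ norm is at most $\theta_\eps\Nrm{w^\eps}{L^2}$. By~\eqref{eq:energy} and Gronwall's inequality, $w^\eps$ is bounded in $L^\infty((0,t),L^2)$, so this source term tends to zero. Applying~\eqref{eq:energy} to $w^\eps-v^\eps$ and using~(a), we obtain $\Nrm{w^\eps(t)-v^\eps(t)}{L^2}\to0$. Properties~(b) and~(c) now give
\begin{equation*}
	\liminf_{\eps\to0}\frac{\Nrm{\tilde u^\eps(t)-u(t)}{H^k}}{\Nrm{w_0^\eps}{H^k}}=\liminf_{\eps\to0}\frac{\eps^k\Nrm{w^\eps(t)}{H^k}}{\eps^k\Nrm{v^\eps(0)}{H^k}}>K.
\end{equation*}
It suffices to take $w_0=w_0^\eps$ with $\eps$ small. The choice $k=s$ and $K=1/\delta$ gives the Lyapunov instability. \qed

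\end{document}
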